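\documentclass[12pt]{amsart}
\usepackage{mathpazo}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\FF}{\mathbb F}
\newcommand{\DD}{\mathbb D}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\bfp}{\overline{\mathbb F}_p}
\newcommand{\CA}{\mathcal A}
\newcommand{\CG}{\mathcal G}
\newcommand{\CU}{\mathcal U}
\newcommand{\cO}{\mathcal O}
\newcommand{\sM}{\mathsf M}
\newcommand{\sW}{\mathsf W}
\newcommand{\p}{\mathfrak p}
\newcommand{\co}{\mathfrak o}
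\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\inv}{inv}

\title[Newton polygons and curves on abelian varieties]{Newton polygons and the genus of curves on abelian varieties over $\overline{\mathbb F}_p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Every abelian variety is an isogeny factor of a Jacobian. We prove that, over $\bfp$, this Jacobian may have to be very large. For each $g$ and all sufficiently large $p$, there are simple abelian varieties of dimension $g$ over $\bfp$ on which every curve has geometric genus at least $cg^2/\log g$, with $c>0$ absolute. For a positive density of primes the bound improves to $cg^2$, the order of Pirola's bound for a very general complex abelian variety. The obstruction comes from Newton polygons whose slopes are badly approximable by fractions with a small common denominator. It applies to arbitrary families of abelian varieties in place of the Torelli locus.

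MSC2020: primary 11G10, 11G20, 14H40; secondary 11G18, 14G35, 14L05.
\end{abstract}

\maketitle

\section{Introduction}

How far can an abelian variety be from a Jacobian? For a simple abelian variety $B$ of dimension $g$ over an algebraically closed field, a natural measure is the least geometric genus $g_{\min}(B)$ of a curve on $B$. This is also the least dimension of a Jacobian having $B$ as an isogeny factor. In particular $g_{\min}(B)\geq g$, with equality exactly when $B$ is isogenous to a Jacobian.

Over $\CC$, Pirola proves that $g_{\min}(B)>g(g-1)/2$ for very general $B$ of dimension $g\geq4$ \cite{Pirola}. Over a countable field there are no very general points, and the problem is much harder. Abelian varieties over $\Qb$ with $g_{\min}(B)>g$ are constructed by Chai--Oort \cite{CO}, Tsimerman \cite{Ts1} and Masser--Zannier \cite{MZ}, and Tsimerman reaches $g_{\min}(B)\geq2g$ in \cite{Ts2}. See \cite{ST2} for function fields.

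These methods rely on heights, large Galois orbits or transcendental parameters, and they do not apply over $\bfp$. Counting curves over one finite field is not enough either, because the curve and the isogeny may be defined over any extension. Shankar and Tsimerman discuss this difficulty and give heuristics in \cite{ST1}. Upper bounds for $g_{\min}$ over finite fields are found in \cite{BL}. To our knowledge, no lower bound of larger order than $g$ was known over $\bfp$.

Characteristic $p$ does provide another isogeny invariant, the Newton polygon. A dimension count suggests that most Newton polygons of large height are unlikely to occur for Jacobians \cite[Expectation 8.5.4]{Oort}. However, this count fails along Shimura subvarieties. Li, Mantovan, Pries and Tang \cite{LMPT} determine the Newton polygons in Moonen's special families of cyclic covers \cite{Moonen}, and they find polygons of high codimension in the Siegel variety which are generic in such a family. They also point out that realizing an abelian variety inside a Jacobian usually gives no information on the remaining slopes.

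In this paper, we identify Newton polygons which remain unlikely on every relevant Shimura subvariety, whatever slopes are added to them. This leads to the following result.

\begin{theorem}[See Theorem \ref{Tgenus}]\label{Tintro1}
Let $g\geq16$.
\begin{enumerate}
\item For every sufficiently large prime $p$, there are infinitely many isogeny classes of simple abelian varieties $B$ of dimension $g$ over $\bfp$ such that
\[g_{\min}(B)>10^{-5}\,\frac{g^2}{\log g}.\]
\item For all sufficiently large primes $p$ that split completely in a certain number field, the same holds with $g_{\min}(B)>g^2/700$.
\end{enumerate}
\end{theorem}

We deduce Theorem \ref{Tintro1} from a result about arbitrary families. Write $\|x\|$ for the distance from $x\in\RR$ to $\ZZ$. For a symmetric Newton polygon $\xi$, in which the slope $\lambda$ has multiplicity $m_\lambda$, and for an integer $f\geq1$, set
\[\kappa_f(\xi)=\sum_{0<\lambda<1/2}m_\lambda^2\,\|2f\lambda\|.\]
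We say that $B/\bfp$ is of \emph{Weyl type} if $K_B=\End^0(B)$ is a CM field of degree $2\dim B$ whose Galois group is as large as possible. Let $K_B^+$ be the maximal real subfield of $K_B$.

\begin{theorem}[See Theorem \ref{Tmain}]\label{Tintro2}
Let $g\geq16$ and $h<g(g-1)$. Let $\CA\to S$ be an abelian scheme of relative dimension at most $h$ over a $\Qb$-variety of dimension at most $n$. Let $\xi$ be a symmetric Newton polygon of height $2g$ such that
\[\kappa_f(\xi)\geq108n+9h\qquad\text{for all }1\leq f\leq 2h/g.\]
Then, for each sufficiently large $p$, only finitely many fields $K_B^+$ arise from abelian varieties $B$ of Weyl type with Newton polygon $\xi$ that are isogeny factors of a fiber of $\CA$ over $\bfp$.
\end{theorem}

The closest earlier work is that of Urbanik and Yang \cite{UY}. For $g\geq16$, they show that the positive-dimensional families of supersingular Jacobians, taken over all $p$, are not dense in the Torelli locus, and that in characteristic $0$ their closure lies in finitely many proper Shimura subvarieties. We use their principle that a condition on crystalline Frobenius constrains the period map, in a way that complex functional transcendence rules out for large $p$. The use of CM fields with maximal Galois group goes back to \cite{CO}.

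To prove Theorem \ref{Tintro2}, we must also work inside the Shimura subvarieties, about which nothing is known in advance, and we must handle factors $B$ that exist only at closed points. There are two main steps. First, the Galois action on the Frobenius eigenvalues of $B$ forces the monodromy to have a large classical factor in its standard representation. This factor gives an auxiliary abelian scheme whose slopes contain a translate of $\xi$. Second, a $p$-divisible group with an action of $\ZZ_{p^f}$ and with such slopes has horizontal flags in special position with respect to the Hodge filtration, to an extent measured by $\kappa_f(\xi)$. Here $f$ is the length of a Frobenius orbit. The slopes of the $\mu$-ordinary polygon of such an orbit lie in $\frac1f\ZZ$ \cite[Section 4.2]{LMPT}, which explains why Diophantine approximation appears.

Our results have some limitations. The lower bound on $p$ depends on $g$ and is not explicit. The abelian varieties we find are not ordinary. The constants are not optimized. Finally, we exclude isogeny classes only; we do not prove that any Newton polygon is absent from the Torelli locus.

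\subsection*{Organization of the paper}\mbox{}

Section \ref{Sprelim} fixes notation and contains basic facts about abelian varieties of Weyl type and about flags.

In Section \ref{Sflags}, we construct horizontal flags from the slopes of a $p$-divisible group.

Section \ref{Smono} studies the monodromy of a family with many factors of Weyl type.

In Section \ref{SShimura}, we introduce the auxiliary Shimura variety and prove Theorem \ref{Tintro2}.

Section \ref{Sapp} contains the application to Jacobians.

\section{Notation and background}\label{Sprelim}

\subsection{Reduction modulo $p$}\mbox{}

Fix $\Qb\subset\CC$ and write $\Gal_k=\Gal(\Qb/k)$ for a number field $k$. For each prime $p$, fix an embedding $\iota_p:\Qb\to\Qb_p$. It defines a valuation $v$ on $\Qb$ with residue field $\bfp$.

A finite collection of varieties, morphisms and abelian schemes over $\Qb$ extends over $\cO_k[1/N]$ for some $k$ and $N$. Using $\iota_p$, it therefore has a reduction over $\bfp$ for large $p$. Two extensions give the same reductions for large $p$. We denote the reduction of $X$ by $X_p$.

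\subsection{Newton polygons}\label{SNP}\mbox{}

Let $A$ be an abelian variety over $\FF_q$, where $q$ is a power of $p$. Its Newton polygon is the multiset of \emph{slopes} $v(\alpha)/v(q)$, as $\alpha$ runs over the eigenvalues of Frobenius on $H^1$. It is symmetric under $\lambda\mapsto1-\lambda$, and its \emph{height} is $2\dim A$. As in \cite{LMPT}, $ord$ denotes $\{0,1\}$ and $\oplus$ denotes union. For $a/d<1/2$ in lowest terms, $(a/d,1-a/d)$ is the polygon in which these two slopes each have multiplicity $d$. For an abelian variety over $\bfp$, Frobenius always refers to a model over a sufficiently large finite field.

Suppose that a number field $L$ acts on $A$ up to isogeny. We use the following standard facts. There is a polynomial $Q\in L[t]$ such that, for each $\rho:L\to\Qb$ and $\ell\neq p$, the characteristic polynomial of Frobenius on the $\rho$-eigenspace of $H^1(A_{\bfp},\Qb_\ell)$ is $\rho(Q)$. If $\p$ is the prime of $L$ induced by $\iota_p\rho$, then the slopes of the $\p$-part of $A[p^\infty]$ are the numbers $v(\alpha)/v(q)$ for the roots $\alpha$ of $\rho(Q)$, each repeated $[L_\p:\QQ_p]$ times. Indeed, $L$ and Frobenius generate a product of fields, and over each of these the $\ell$-adic and crystalline cohomology groups are free of the same rank.

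\subsection{Abelian varieties of Weyl type}\mbox{}

Throughout the paper, $g\geq16$. Let $\sW_g=(\ZZ/2\ZZ)^g\rtimes S_g$ be the group of signed permutations.

\begin{definition}
An abelian variety $B$ of dimension $g$ over $\bfp$ is of \emph{Weyl type} if $K_B=\End^0(B)$ is a CM field of degree $2g$ whose Galois closure has group $\sW_g$.
\end{definition}

Such a $B$ is simple, and every power of its Frobenius generates $K_B$.

\begin{notation}
Let $\Pi=\Qb^\times\otimes_\ZZ\QQ$, written additively, and let $[\alpha]\in\Pi$ be the class of $\alpha$. The valuation $v$ is a linear form on $\Pi$. As a $\Gal_\QQ$-module, $\Pi$ is a union of representations of finite groups, so it is semisimple.

Let $B$ be of Weyl type, with Frobenius eigenvalues $\pi_1,\ldots,\pi_{2g}$, where $\pi_i\pi_{g+i}=q$. For $i\leq g$, set $e_i=[\pi_i]-\frac12[q]\neq0$. The Galois group permutes the $\pm e_i$ through $\sW_g$. Since $\sW_g$ acts irreducibly on $\QQ^g$, the $e_i$ are a basis of a submodule $E_B\subset\Pi$. Fix an equivariant projection $\pr:\Pi\to E_B$. Then $\pr[q]=0$, so $\pr[\pi_i]=e_i$ and $\pr[\pi_{g+i}]=-e_i$. Let
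\[\Sigma_B=\QQ e_1\cup\cdots\cup\QQ e_g\]
be the union of the coordinate axes.
\end{notation}

\begin{lemma}\label{Ltrans}
Let $B$ be of Weyl type.
\begin{enumerate}
\item Let $k/\QQ$ be a finite Galois extension into which $K_B^+$ does not embed. Then every open subgroup of $\Gal_k$ of index less than $g$ is transitive on $\pi_1,\ldots,\pi_{2g}$.
\item Let $\Pi'\subset\Pi$ be a finite-dimensional subspace. Then $\pr(\Pi')=0$, unless $K_B^+$ lies in a finite set depending only on $\Pi'$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The image of $\Gal_k$ is a normal subgroup of $\sW_g$ with nontrivial image in $S_g$. The latter image contains the alternating group $A_g$. Taking commutators, we see that the image of $\Gal_k$ contains the group $\sW'$ generated by $A_g$ and the even sign changes. The group $A_g$ acts trivially on every set with fewer than $g$ elements, and its normal closure in $\sW'$ is $\sW'$. So the image of a subgroup of index less than $g$ still contains $\sW'$, which is transitive.

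(2) Choose a finite Galois extension $k/\QQ$ such that $\Gal_k$ fixes $\Pi'$. If $K_B^+$ does not embed in $k$, then $\Gal_k$ is transitive on the $\pm e_i$, so it fixes no nonzero vector of $E_B$.
\end{proof}

\begin{lemma}\label{Laxes}\mbox{}
\begin{enumerate}
\item If $\alpha\in\Pi$ has fewer than $2g(g-1)$ Galois conjugates, then $\pr(\alpha)\in\Sigma_B$.
\item Let $P,P'\subset E_B$ be such that $P+P'$ lies in a translate of $\Sigma_B$. If $\#P'\geq2$, then $P$ lies on an affine line.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) A vector with exactly $j$ nonzero coordinates has at least $2^j\binom gj$ conjugates. This number is log-concave in $j$. For $2\leq j\leq g$, it is therefore at least $\min\{2g(g-1),2^g\}=2g(g-1)$.

(2) It suffices to show, for $\beta=\sum\beta_ie_i\neq0$, that the points $x\in\Sigma_B$ with $x+\beta\in\Sigma_B$ are collinear. If $\beta$ has one nonzero coordinate, then $x\in\QQ\beta$. If it has two, $\beta_i$ and $\beta_j$, then $x=-\beta_ie_i$ or $x=-\beta_je_j$. If it has more, there is no such $x$.
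\end{proof}

The next result follows the construction of Lenstra and Oort \cite{LO}.

\begin{proposition}\label{Pexist}
Let $p$ be any prime and let $\xi$ be a symmetric Newton polygon of height $2g$ without the slope $1/2$. Then infinitely many fields occur as $K_B^+$, for $B/\bfp$ of Weyl type with Newton polygon $\xi$.
\end{proposition}

\begin{proof}
Write $\xi=\bigoplus_i(\lambda_i,1-\lambda_i)$, where $\lambda_i<1/2$ has denominator $d_i\geq1$ and $\sum d_i=g$. By weak approximation, there is a monic even polynomial $R\in\QQ[t]$ of degree $2g$ with the following properties:
\begin{itemize}
\item its complex roots are distinct and purely imaginary;
\item over $\QQ_p$, it equals $\pm\prod_iQ_i(t)Q_i(-t)$ with $Q_i$ irreducible of degree $d_i$;
\item for each conjugacy class of $\sW_g$, there is an auxiliary prime modulo which $R$ is separable and Frobenius has that signed cycle type.
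\end{itemize}
The Galois group of $R$ meets every conjugacy class of $\sW_g$, so it equals $\sW_g$. Thus $K=\QQ[t]/(R)$ is a CM field whose only proper subfields are $K^+$ and $\QQ$. The auxiliary primes may be any distinct large primes, and one of them is inert in $K^+$. Taking them to split completely in finitely many given fields, we make $K^+$ different from all of those fields.

The primes of $K$ above $p$ form pairs $\mathfrak P_i\neq\overline{\mathfrak P}_i$ of local degree $d_i$. For a sufficiently divisible $r$, there is a principal ideal $(\alpha)$ with $(\alpha\bar\alpha)=(p^r)$ and $v_{\mathfrak P_i}(\alpha)=\lambda_iv_{\mathfrak P_i}(p^r)$. Then $\pi=p^r\alpha/\bar\alpha$ is a Weil $p^{2r}$-number with slope $\lambda_i$ at $\mathfrak P_i$. No power of $\pi$ is real, so every power generates $K$. The local invariants $\lambda_id_i$ are integers. By Honda--Tate theory \cite{Tate}, $\pi$ defines an abelian variety $B$ of dimension $g$ with Newton polygon $\xi$ and $K_B=K$.
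\end{proof}

\subsection{Flags}\mbox{}

Let $U$ be a vector space of dimension $m$, let $\omega\subset U$ be a subspace, and let $N=(N_1\subset\cdots\subset N_m)$ be a complete flag. Define a word in the letters $0$ and $1$ by
\[\epsilon_i=\dim(\omega\cap N_i)-\dim(\omega\cap N_{i-1}),\]
and set
\[\inv(\omega,N)=\#\{(i,j): i<j,\ \epsilon_i=1,\ \epsilon_j=0\}.\]
For $\dim\omega$ fixed, this differs from $\sum_i\dim(\omega\cap N_i)$ by a constant. So it is upper semicontinuous in $(\omega,N)$.

\begin{lemma}\label{LSchubert}
Let $\check D$ be a Grassmannian of $\CC^m$, or a connected component of the variety of Lagrangian subspaces for a nondegenerate alternating or symmetric form on $\CC^m$. For any complete flag $N$ and any $I$, the closed set $\{\omega\in\check D:\inv(\omega,N)\geq I\}$ has codimension at least $(I-1)/3$.
\end{lemma}

\begin{proof}
Let $G$ be the corresponding group $\SL_m$, $\Sp_m$ or $\mathrm{SO}_m$. The dimension of the set is upper semicontinuous in $N$ and constant on $G$-orbits. The closure of the orbit of $N$ contains a fixed point of a Borel subgroup of $G$. So we may assume that $N$ is such a fixed point. In the last two cases, this gives $N_i^\perp=N_{m-i}$.

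The word of $\omega$ now determines its Schubert cell. Let $s=\dim(\omega\cap N_{m/2})$ in the last two cases. The codimension of the cell is $\inv$, $(\inv+s)/2$ or $(\inv-s)/2$ respectively. In the last case, the first half of the word has $s$ ones and the second half has $s$ zeros. Hence $\inv\geq s^2\geq3s-2$, and so $(\inv-s)/2\geq(\inv-1)/3$.
\end{proof}

\section{Newton polygons and horizontal flags}\label{Sflags}

In this section, $\Bbbk$ is the separable closure of a finitely generated extension of $\bfp$. Let $\ZZ_{p^f}$ and $\breve\ZZ_p$ be the rings of Witt vectors of $\FF_{p^f}$ and $\bfp$.

For a $p$-divisible group $\CG$ over $\Bbbk$, let $\DD(\CG)$ be the value on $\Bbbk$ of its contravariant Dieudonn\'e crystal \cite{BBM}. This vector space has a connection and a Hodge subspace $\omega$, whose dimension is the sum of the slopes of $\CG$. Both $\DD$ and $\omega$ are exact in $\CG$. For an abelian variety $A$, the space $\DD(A[p^\infty])$ is $H^1_{\rm dR}(A)$ with its Gauss--Manin connection and Hodge filtration.

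If $\ZZ_{p^f}$ acts on $\CG$, then $\DD(\CG)=\bigoplus_{i\in\ZZ/f\ZZ}\DD_i$ and $\omega=\bigoplus\omega_i$. The eigenspaces $\DD_i$ are horizontal, have equal dimensions, and are permuted cyclically by Frobenius. We write $fr_\lambda$ for the multiplicity of the slope $\lambda$ in $\CG$.

\begin{proposition}\label{Pflags}
Let $\CG$ be a $p$-divisible group over $\Bbbk$ with an action of $\ZZ_{p^f}$. Let $\Lambda$ be a set of slopes $\lambda$ of $\CG$ with $r_\lambda\geq2$. Then there are complete flags $N^{(i)}$ of horizontal subspaces of $\DD_i$ such that
\[\sum_{i\in\ZZ/f\ZZ}\inv(\omega_i,N^{(i)})\ \geq\ \sum_{\lambda\in\Lambda}\left(\frac{r_\lambda^2\,\|f\lambda\|}{9}-\frac f4\right).\]
\end{proposition}

\begin{proof}
The group $\CG$ has a slope filtration \cite[Corollary 13]{Zink}, which is preserved by $\ZZ_{p^f}$. Horizontal flags for the graded pieces combine to give horizontal flags for $\CG$. The resulting words are concatenations, so $\inv$ is at least the sum of its values on the pieces. We may therefore assume that $\CG$ has a single slope $\lambda$. Put $r=r_\lambda$.

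\emph{Step 1: horizontal subspaces.}
By \cite[Theorem 2.1]{OZ}, $\CG$ is isogenous to a completely slope divisible group. On this group, a power of Frobenius divided by a power of $p$ is an isomorphism. Since $\Bbbk$ is separably closed, the group then descends to a finite field \cite[\S1]{OZ}. Thus $\CG$ is isogenous to $\CG_0\times\Bbbk$ for some $\CG_0$ over $\bfp$. All endomorphisms of $\CG_0\times\Bbbk$ are defined over $\bfp$, so $\ZZ_{p^f}$ acts on $\CG_0$ up to isogeny.

Let $R\supset\breve\ZZ_p$ be a Cohen ring of $\Bbbk$, with a lift $\sigma$ of Frobenius. Let $\sM$ be the value on $R$ of the crystal of $\CG$, so that $\sM/p\sM=\DD(\CG)$. Let $\Phi:\sigma^*\sM\to\sM$ be Frobenius. Its image contains $p\sM$, and its kernel modulo $p$ is $\sigma^*\omega$. If $\sM_0$ is the Dieudonn\'e module of $\CG_0$, then
\[\sM[1/p]=\sM_0\otimes_{\breve\ZZ_p}R[1/p],\]
compatibly with $\Phi$, and the elements of $\sM_0$ are horizontal.

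For a subspace $P\subset\sM_0[1/p]$, set $\sM(P)=\sM\cap(P\otimes R)$. This is a horizontal direct summand of $\sM$. Its reduction $\overline\sM(P)$ is a horizontal subspace of $\DD(\CG)$ of dimension $\dim P$. In particular, a complete flag in the $i$th eigenspace of $\sM_0[1/p]$ gives a complete horizontal flag in $\DD_i$. This is all that is needed if $\lambda\notin\Lambda$, so assume $r\geq2$.

\emph{Step 2: an average.}
Set $\delta(P)=\dim(\overline\sM(P)\cap\omega)$. The cokernel of $\Phi:\sigma^*\sM(P)\to\sM(\Phi P)$ is killed by $p$, because $p\Phi^{-1}$ preserves the lattices and $\sigma^*\sM(P)$ is saturated. The length of this cokernel is therefore the dimension of the kernel modulo $p$, which is $\delta(P)$. It follows that $\sum_{j<J}\delta(\Phi^jP)$ is the length of the cokernel of
\[\Phi^J:(\sigma^J)^*\sM(P)\to\sM(\Phi^JP).\]
Let $J$ run over sufficiently divisible integers, so that $\Phi^J\sM_0=p^{J\lambda}\sM_0$. With $\sM_0\otimes R$ in place of $\sM$, the length is exactly $J\lambda\dim P$. The two lattices are commensurable, so
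\begin{equation}\label{Eaverage}
\sum_{j=0}^{J-1}\delta(\Phi^jP)=J\lambda\dim P+O(1).
\end{equation}

\emph{Step 3: the flags.}
Let $r_1=\lfloor r/2\rfloor$ and $r_2=r-r_1$. Take $P$ of dimension $r_1$ in the $0$th eigenspace. The sums of $\delta(\Phi^jP)$ over successive blocks of $f$ indices are integers, and by \eqref{Eaverage} their mean tends to $r_1f\lambda$. After replacing $P$ by some $\Phi^{jf}P$, we thus have
\[\sum_{i=0}^{f-1}\delta_i\geq r_1f\lambda,\qquad\text{where }\delta_i=\delta(\Phi^iP).\]
Let $N^{(i)}$ be a complete horizontal flag in $\DD_i$ passing through $\overline\sM(\Phi^iP)$. Write $\dim\omega_i=rw_i$ and $\delta_i=r_1w_i+t_i$. Then $0\leq w_i\leq1$, $\sum w_i=f\lambda$ and $\sum t_i\geq0$.

The word of $\omega_i$ has $\delta_i$ ones among its first $r_1$ letters, and $r_2(1-w_i)+t_i$ zeros among the others. Since $0\leq r_2-r_1\leq1$,
\begin{align*}
\inv(\omega_i,N^{(i)})&\geq(r_1w_i+t_i)\bigl(r_2(1-w_i)+t_i\bigr)\\
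&=r_1r_2w_i(1-w_i)+r_1t_i+(r_2-r_1)(1-w_i)t_i+t_i^2\\
&\geq r_1r_2w_i(1-w_i)+r_1t_i-1/4.
\end{align*}
Now sum over $i$. The result follows from $r_1r_2\geq2r^2/9$ and
\[\sum_iw_i(1-w_i)\geq\frac12\sum_i\|w_i\|\geq\frac12\|f\lambda\|.\qedhere\]
\end{proof}

\section{Monodromy of families with many factors of Weyl type}\label{Smono}

Fix an integer $h<g(g-1)$ and a symmetric Newton polygon $\xi$ of height $2g$. Fix also a non-principal ultrafilter on the set of primes, to be chosen in Section \ref{Sconclusion}. A statement holds for \emph{almost all} $p$ if the set of primes where it holds belongs to the ultrafilter.

\subsection{Critical families}\mbox{}

Let $\CA\to X$ be an abelian scheme of relative dimension at most $h$ over a $\Qb$-variety.

\begin{definition}
A \emph{pair} $(x,B)$ in characteristic $p$ consists of a point $x\in X_p(\bfp)$ and an isogeny factor $B$ of $\CA_x$ which is of Weyl type and has Newton polygon $\xi$.

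A subset of $X_p$ is \emph{rich} if the pairs with $x$ in this subset give infinitely many fields $K_B^+$. A statement holds for \emph{most} pairs if it holds whenever $K_B^+$ lies outside a finite set, which may depend on $p$.

The family $\CA\to X$ is \emph{critical} if $X_p$ is rich for almost all $p$ and no proper closed subvariety of $X$ has this property.
\end{definition}

A finite union is rich exactly when one of its members is rich. So the base of a critical family is irreducible. A critical family remains critical after restriction to a dense open subset or pullback to a connected finite \'etale cover. We use these two operations freely.

\begin{lemma}\label{Lcritical}
Let $\CA\to S$ have relative dimension at most $h$, with $S_p$ rich for almost all $p$. Then there is a critical family of relative dimension at most $h$, over a smooth base of dimension at most $\dim S$, whose geometric generic fiber is simple and has all its endomorphisms defined over the base.
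\end{lemma}

\begin{proof}
By Noetherian induction, the restriction of $\CA$ to some closed subvariety $X$ is critical. After shrinking $X$ and passing to a cover, $X$ is smooth and $\CA$ is isogenous to a product of abelian schemes of the required kind. An abelian variety of Weyl type is simple. So for one of these factors $X_p$ is rich for almost all $p$, and this factor is critical.
\end{proof}

From now on, $\CA\to X$ is a critical family as in Lemma \ref{Lcritical}.

\subsection{The tensor decomposition}\label{Stensor}\mbox{}

Let $V$ be the rational $H^1$ of a Hodge generic complex fiber, and let $M$ be its Mumford--Tate group. After passing to a cover, the Zariski closure $H$ of the monodromy group is connected. It is a normal subgroup of $M^{\rm der}$ \cite[Theorem 1]{Andre}. Let $\widetilde H$ be its simply connected cover, and write $\widetilde H_\CC=H_1\times\cdots\times H_t$ with the $H_j$ simple.

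Let $F$ be the center of $\End^0(\CA)$. It is a number field, and $V_\CC=\bigoplus_{\tau:F\to\CC}V_\tau$. Each $V_\tau$ is isotypic for $M$, hence also for $H$. So
\begin{equation}\label{Etensor}
V_\tau=U_0\otimes U_1\otimes\cdots\otimes U_t,
\end{equation}
where $\widetilde H$ acts trivially on $U_0$ and, for $j\geq1$, $U_j$ is an irreducible representation of $H_j$. By the classification of Satake and Deligne \cite[1.3.9, 2.3.7]{Deligne}, a nontrivial $U_j$ is one of the following: an exterior power of the standard representation of a special linear group; a spin or half-spin representation; or the standard representation of $\Sp_m$ or $\Spin_m$ with $m$ even.

Extend $\CA\to X$, its endomorphisms and one point of $X$ over $\cO_k[1/N]$, with smooth base $\mathcal X$. Fix a prime $\ell\mid N$ and identify $\Qb_\ell$ with $\CC$. Let $\mathbf G\subset\GL(V_\CC)$ be the identity component of the Zariski closure of the image of $\pi_1(\mathcal X)$. Since $H_\CC$ is semisimple and normal in $\mathbf G$, the group $\mathbf G$ is the product of $H_\CC$ and its centralizer.

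For $x\in X_p(\bfp)$, the Frobenius element $\varphi$ of $x$ over a sufficiently large finite field lies in $\mathbf G$. Hence
\begin{equation}\label{Efrob}
\varphi=(\varphi_1,\ldots,\varphi_t)\cdot z,
\end{equation}
where $\varphi_j\in H_j$, and $z$ commutes with $\widetilde H$ and with the endomorphisms of $\CA$. On $V_\tau$, the element $\varphi$ acts as $\varphi_0\otimes\varphi_1\otimes\cdots\otimes\varphi_t$ for some $\varphi_0\in\GL(U_0)$. Like $\varphi$, the factors are semisimple. Their eigenvalues are algebraic, because the ratios of these eigenvalues are algebraic and $\det\varphi_j=1$ for $j\geq1$.

\begin{lemma}\label{Lconstant}
For $p\nmid N$, there is a finite-dimensional subspace of $\Pi$ which, for every $x\in X_p(\bfp)$, contains the classes of all ratios of eigenvalues of $\varphi_0$.
\end{lemma}

\begin{proof}
The group $\pi_1(\mathcal X)$ acts on $\End_H(V_\tau)=\End(U_0)$. It is a quotient of the fundamental group of the generic fiber, and the geometric fundamental group acts trivially. Since $\mathcal X$ has a section, the action factors through $\pi_1(\Spec\cO_k[1/N])$. So $\varphi$ acts on $\End(U_0)$ as a conjugate of a power of one operator, which depends only on $p$. The eigenvalues of $\varphi$ on $\End(U_0)$ are the ratios in question.
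\end{proof}

\subsection{The large factor}\mbox{}

\begin{proposition}\label{Plarge}
We have $[F:\QQ]\leq h/g$. For each $\tau$, exactly one factor $U_j$ in \eqref{Etensor} has dimension $m\geq2g$. It satisfies $j\geq1$, the group $H_j$ is $\SL_m$, $\Sp_m$ or $\Spin_m$, and $U_j$ is the standard representation or its dual.
\end{proposition}

\begin{proof}
Fix a large $p$ such that $X_p$ is rich. Each assertion below holds for most pairs $(x,B)$, so there is a pair satisfying all of them.

By Section \ref{SNP}, the characteristic polynomials of $\varphi$ on the spaces $V_\tau$ are conjugate, with coefficients in the Galois closure of $F$. So each of them has some $\pi_i$ as a root. By Lemma \ref{Ltrans}(1), each has all $2g$ of the $\pi_i$ as roots. Thus $2g\leq\dim V_\tau\leq2h/[F:\QQ]$.

Let $P_j\subset E_B$ be the image under $\pr$ of the set of eigenvalues of $\varphi_j$ on $U_j$. An eigenvalue of $\varphi$ has at most $2h<2g(g-1)$ conjugates. By Lemma \ref{Laxes}(1),
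\[\{\pm e_1,\ldots,\pm e_g\}\subset P_0+P_1+\cdots+P_t\subset\Sigma_B.\]
Suppose two of the sets have more than one element, and let $P_j$ be one of them. By Lemma \ref{Laxes}(2), both $P_j$ and $\sum_{i\neq j}P_i$ lie on lines. Then their sum lies in a plane, which is absurd.

So there is exactly one $j$ with $\#P_j>1$. The set $P_j$ lies in a translate of $\Sigma_B$, has at least $2g$ elements, and affinely spans $E_B$. In particular $\dim U_j\geq2g$. No other factor is this large, since $\dim V_\tau<4g^2$. By Lemmas \ref{Lconstant} and \ref{Ltrans}(2), $P_0$ is a point, so $j\geq1$.

It remains to exclude the other representations in the list of Section \ref{Stensor}. Choose a maximal torus of $H_j$ containing $\varphi_j$. The rule $\chi\mapsto\pr[\chi(\varphi_j)]$ defines a linear map from the rational character space onto $E_B$, and $P_j$ is the image of the set of weights of $U_j$.

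Suppose that $H_j=\SL_r$ and, up to duality, $U_j=\bigwedge^i\CC^r$ with $2\leq i\leq r/2$. The images $a_1,\ldots,a_r$ of the weights of $\CC^r$ affinely span $E_B$. So $r>g$, and we may assume that $a_1,\ldots,a_5$ are affinely independent. Then $P_j$ contains
\[\{a_1,a_2,a_3\}+\{a_4,a_5\}+(a_6+\cdots+a_{i+3}),\]
which contradicts Lemma \ref{Laxes}(2).

Suppose that $U_j$ is a spin or half-spin representation. Then $P_j$ consists of the vectors $\frac12(\pm a_1\pm\cdots\pm a_r)$, possibly with a parity condition on the signs, where $a_1,\ldots,a_r$ span $E_B$. We may assume that $a_1,\ldots,a_5$ are linearly independent. As $r>5$, some weight has its first five signs negative. So $P_j$ contains a translate of
\[\{0,\ a_1+a_2,\ a_1+a_3\}+\{0,\ a_4+a_5\},\]
which again contradicts Lemma \ref{Laxes}(2).
\end{proof}

\section{Shimura varieties}\label{SShimura}

We keep the notation of Section \ref{Smono}. Fix $\tau$, and let $U=U_j$ be the factor of dimension $m\geq2g$ in Proposition \ref{Plarge}.

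\subsection{An auxiliary Shimura datum}\label{Saux}\mbox{}

We separate $U$ from the other tensor factors, using a variant of Deligne's construction \cite[2.3.10]{Deligne}.

Let $H'$ be the $\QQ$-simple factor of $\widetilde H$ with $H_j\subset H'_\CC$. Its adjoint group is a factor of $M^{\rm ad}$, so it inherits a Shimura datum. Let $\Omega$ be the corresponding Hermitian symmetric domain and $\check\Omega$ its compact dual. A point of $\Omega$ determines a fractional Hodge cocharacter $\mu$ of $H'_\CC$, with $\bar\mu=\mu^{-1}$.

Let $W_0$ be the irreducible $\QQ$-representation of $H'$ whose complexification contains $U$. Let $F_0$ be the center of $\End_{H'}(W_0)$. The embeddings of $F_0$ correspond to the Galois conjugates of $U$. Each conjugate is the large factor of some $V_{\tau'}$, so $[F_0:\QQ]\leq[F:\QQ]$. The group $H'_\RR$ has a compact inner form, so complex conjugation takes each representation to its dual. This operation commutes with the Galois action, and thus $F_0$ is totally real or CM.

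Choose an imaginary quadratic field $L_0$ which does not embed in $F_0$, and set
\[L=F_0\otimes L_0,\qquad W=W_0\otimes L_0,\qquad D=\End_{H'}(W_0)\otimes L_0.\]
Then $L$ is a CM field with
\begin{equation}\label{Edegree}
[L:\QQ]\leq2h/g,
\end{equation}
and $D$ is a central simple $L$-algebra, say of degree $\nu$. We have
\[W_\CC=\bigoplus_{\rho:L\to\CC}W_\rho,\qquad W_\rho=U_\rho\otimes\CC^\nu,\]
where $U_\rho$ is a conjugate of $U$ and $D\otimes_\rho\CC=M_\nu(\CC)$ acts on $\CC^\nu$. Exactly one simple factor of $H'_\CC$ acts nontrivially on $U_\rho$, and we say that $\rho$ \emph{belongs} to it. Since $U_\rho$ is the standard representation or its dual, at most four embeddings $\rho$ belong to any one factor.

If $\rho$ belongs to a non-compact factor, then $\mu$ has exactly two weights on $U_\rho$ and they differ by $1$, because $V$ has only two Hodge types. In this case, let $W_\rho^{1,0}$ and $W_\rho^{0,1}$ be the upper and lower weight spaces. If $\rho$ belongs to a compact factor, give all of $W_\rho$ type $(1,0)$ or type $(0,1)$, according to the restriction of $\rho$ to $L_0$.

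This defines a variation of Hodge structure of weight one on $W$ over $\Omega$, which commutes with $D$. The Hodge structures factor through the group $M'$ generated by the image of $H'$ and the torus $\{l\in L^\times:l\bar l\in\mathbb G_m\}$. Modulo scalars, this torus is compact over $\RR$. So the Weil operator induces a Cartan involution of $M'/\mathbb G_m$, and $W$ has a polarization preserved by $M'$ up to scalars \cite[1.1.15, 2.3.2]{Deligne}.

We obtain a connected Shimura variety of Hodge type $\Sh=\Gamma\backslash\Omega$ over $\Qb$, with $\Gamma$ neat. It carries an abelian scheme $\CA'$ with $H^1=W$, and an order $\cO\subset D$ acts on $W$ through endomorphisms of $\CA'$.

After passing to a finite \'etale cover of $X$, the period map induces a morphism $u:X\to\Sh$. It is defined over $\Qb$. Indeed, morphisms of Shimura varieties are defined over $\Qb$, and so is a lift of a $\Qb$-morphism through a finite $\Qb$-morphism. We apply this to the map from the Shimura variety of $M$ to the Siegel variety, and to the map from $\Sh$ to the Shimura variety of $H'^{\rm ad}$. After a further cover, the algebraic monodromy group of $V\oplus u^*W$ is the image of $\widetilde H$.

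Let $Y$ be a smooth affine dense open subset of the closure of $u(X)$, and replace $X$ by $u^{-1}(Y)$. The monodromy of $Y$ is Zariski dense in $H'^{\rm ad}$. Hence $Y$ lies in no proper special subvariety of $\Sh$.

\subsection{Slopes of the auxiliary abelian scheme}\label{Sslopes}\mbox{}

Fix $\rho_0$ with $U_{\rho_0}=U$. Let $p$ be large, so that $p$ is unramified in $L$ and $\cO\otimes\ZZ_p\cong M_\nu(\cO_L\otimes\ZZ_p)$. Let $\p$ be the prime of $L$ induced by $\iota_p\rho_0$, and let $f$ be its residue degree. A primitive idempotent in $M_\nu(\cO_{L,\p})$ cuts out a summand $\CG$ of $\CA'[p^\infty]$ over $Y_p$. It has height $fm$ and an action of $\cO_{L,\p}=\ZZ_{p^f}$.

\begin{proposition}\label{Pslopes}
Let $p$ be large. For most pairs $(x,B)$, the following hold.
\begin{enumerate}
\item The vector $e_1$ lies in the span in $\Pi$ of the Frobenius eigenvalues of $\CA'_{u(x)}$.
\item There is $\gamma\in\QQ$ such that, for each slope $\lambda$ of $\xi$, the group $\CG_{u(x)}$ has the slope $\lambda+\gamma$ with multiplicity at least $fm_\lambda$.
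\end{enumerate}
\end{proposition}

\begin{proof}
The argument for \eqref{Efrob} applies to $\CA\times u^*\CA'$. The element $z$ commutes with $\widetilde H$ and $D$, so it acts on $W_{\rho_0}$ by a scalar $c$.

Regard multisets of eigenvalues as elements of the group ring $\ZZ[\Pi]$, which is a domain. Let $a$ be the multiset of $c\varphi_j$ on $U$. Let $b$ be the multiset of $c^{-1}\bigotimes_{i\neq j}\varphi_i$ on $\bigotimes_{i\neq j}U_i$. Then the multisets of $\varphi$ on $W_{\rho_0}$ and on $V_\tau$ are $\nu a$ and $ab$.

Let $k$ be the compositum of the Galois closures of $F$ and $L$. By Section \ref{SNP}, $\Gal_k$ fixes $a$ and $ab$. So it also fixes $b$. The multiset $b$ has at most $2h/m\leq h/g<g$ elements.

We saw in the proof of Proposition \ref{Plarge} that $\pi_1$ occurs in $V_\tau$. Write $[\pi_1]=\alpha+\beta$, with $\alpha$ in $a$ and $\beta$ in $b$. The stabilizer of $\beta$ in $\Gal_k$ has index less than $g$. By Lemma \ref{Ltrans}(1), it is transitive on the $\pi_i$. Therefore $a$ contains the $2g$ distinct elements $[\pi_i]-\beta$.

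Part (1) follows since $2e_1=[\pi_1]-[\pi_{g+1}]$. Part (2) follows from Section \ref{SNP}, with $\gamma=-v(\beta)/v(q)$.
\end{proof}

\subsection{The Ax--Schanuel theorem}\mbox{}

\begin{theorem}[{\cite[Theorem 1.1]{MPT}}]\label{TAS}
Let $\mathcal W\subset\Omega\times\Sh(\CC)$ be an analytic component of the intersection of $\Omega\times\Sh(\CC)$ with an algebraic subvariety of $\check\Omega\times\Sh_\CC$. Let $\mathcal C$ be an irreducible component of the intersection of $\mathcal W$ with the graph of $\Omega\to\Sh(\CC)$. If $\dim\mathcal W<\dim\mathcal C+\dim\Omega$, then the image of $\mathcal C$ lies in a proper weakly special subvariety of $\Sh$.
\end{theorem}

\begin{lemma}\label{LAS}
Let $y:\Delta\to Y(\CC)$ be a non-constant holomorphic map from a disc, whose image lies in no proper closed $\Qb$-subvariety of $Y$. Let $\tilde y:\Delta\to\Omega$ be a lift. Then the Zariski closure $T$ of $\tilde y(\Delta)$ in $\check\Omega$ has codimension less than $\dim Y$.
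\end{lemma}

\begin{proof}
Otherwise $T\times\overline Y$ has dimension at most $\dim\Omega$, and it meets the graph along the curve $(\tilde y,y)$. By Theorem \ref{TAS}, $y(\Delta)$ lies in a proper weakly special subvariety of positive dimension.

Such a subvariety is a fiber of a product decomposition of a special subvariety. Since $H'^{\rm ad}$ is $\QQ$-simple, this special subvariety is not $\Sh$. It is defined over $\Qb$, so it contains $Y$. This is a contradiction.
\end{proof}

\subsection{Conclusion}\label{Sconclusion}\mbox{}

\begin{theorem}\label{Tmain}
Let $g\geq16$ and $h<g(g-1)$. Let $\CA\to S$ be an abelian scheme of relative dimension at most $h$ over a $\Qb$-variety of dimension at most $n$. Let $\xi$ be a symmetric Newton polygon of height $2g$. Let $\mathcal K_p$ be the set of fields $K_B^+$, as $B$ runs over the isogeny factors of the fibers $\CA_x$, $x\in S_p(\bfp)$, which are of Weyl type with Newton polygon $\xi$.
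\begin{enumerate}
\item If $\kappa_f(\xi)\geq108n+9h$ for all $1\leq f\leq2h/g$, then $\mathcal K_p$ is finite for all sufficiently large $p$.
\item If $\kappa_1(\xi)\geq108n+9h$, then there is a number field $k$ such that $\mathcal K_p$ is finite for all sufficiently large $p$ that split completely in $k$.
\end{enumerate}
\end{theorem}

\begin{proof}
Suppose the conclusion fails. Then there is a non-principal ultrafilter such that $S_p$ is rich for almost all $p$. In case (2), $S_p$ is rich for infinitely many primes that split completely in any given number field. So we may also arrange that, for each number field, almost all $p$ split completely in it.

Replace the family by a critical one as in Lemma \ref{Lcritical}, and construct $u:X\to Y$ as in Section \ref{Saux}. Then $\dim Y\leq n$. By \eqref{Edegree}, the residue degree $f$ is at most $2h/g$. In case (2), $f=1$ for almost all $p$. So in both cases, for almost all $p$,
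\begin{equation}\label{Ekappa}
\kappa_f(\xi)\geq108n+9h.
\end{equation}

For each $\rho$, choose an idempotent of rank one in $D\otimes_\rho\Qb$. It cuts out a summand $\CU_\rho$ of $H^1_{\rm dR}(\CA'/Y)$ of rank $m$, with a connection and a Hodge subbundle $\omega_\rho$. The associated local system has fiber $U_\rho$. Shrinking $Y$ and $X$, we may assume that $\CU_\rho$ and $\omega_\rho$ are free.

\emph{Step 1: a non-constant point in characteristic $p$.}
For almost all $p$, choose a minimal closed subset $Z_p\subset Y_p$ whose preimage in $X_p$ is rich. It is irreducible. It is not a point, by Proposition \ref{Pslopes}(1) and Lemma \ref{Ltrans}(2). Since the family is critical, any given nonzero regular function on $Y$ is not identically zero on $Z_p$, for almost all $p$.

Let $\Bbbk_p$ be a separable closure of the function field of $Z_p$, and let $y_p\in Y_p(\Bbbk_p)$ be the generic point of $Z_p$. Choose a nonzero $\bfp$-derivation of the function field and extend it to a derivation $\partial_p$ of $\Bbbk_p$. Some coordinate of $y_p$ has nonzero derivative.

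\emph{Step 2: horizontal flags.}
The Newton polygon of $\CG$ is constant on a dense open subset of $Z_p$. By minimality, the preimage of this subset is rich. So Proposition \ref{Pslopes}(2) describes slopes of $\CG_{y_p}$, for some $\gamma$ depending on $p$.

Let $\co$ be the set of the $f$ embeddings $\rho$ such that $\iota_p\rho$ induces $\p$. Idempotents of rank one in $M_\nu(\bfp)$ are conjugate. Hence the eigenspaces of $\DD(\CG_{y_p})$, with their connections and Hodge subspaces, are isomorphic to the spaces $y_p^*\CU_\rho$ for $\rho\in\co$.

Apply Proposition \ref{Pflags} to the set $\Lambda$ of the numbers $\lambda+\gamma$, where $\lambda\neq0,1/2,1$ is a slope of $\xi$. These satisfy $r_{\lambda+\gamma}\geq m_\lambda\geq2$, and $\#\Lambda\leq g$. Moreover $m_\lambda=m_{1-\lambda}$ and
\[\|f(\lambda+\gamma)\|+\|f(1-\lambda+\gamma)\|\geq\|2f\lambda\|.\]
We obtain complete horizontal flags $N_\rho$ in $y_p^*\CU_\rho$ such that, by \eqref{Ekappa}, the integers $I_\rho=\inv(\omega_\rho,N_\rho)$ satisfy
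\begin{equation}\label{Einv}
\sum_{\rho\in\co}I_\rho\ \geq\ \frac{\kappa_f(\xi)}9-\frac{fg}4\ \geq\ 12n+\frac h2.
\end{equation}
There are finitely many possibilities for $\co$ and the $I_\rho$, so they are the same for almost all $p$.

\emph{Step 3: passage to characteristic $0$.}
The ultraproduct of the $(\Bbbk_p,\partial_p)$ is a differential field $(\Bbbk_\infty,\partial)$ of characteristic $0$, whose constants contain $\Qb$. The points $y_p$ define a point $y_\infty\in Y(\Bbbk_\infty)$. By Step 1, it lies over the generic point of $Y$, and one of its coordinates has nonzero derivative.

A flag is given by an invertible matrix. That the flag is horizontal for the derivation, and has a given value of $\inv$, is expressed by finitely many polynomial equations and inequations. They involve the entries of the matrix, the coordinates of the point, and their first derivatives, and they do not depend on $p$. So the $N_\rho$ define $\partial$-horizontal flags in $y_\infty^*\CU_\rho$ with the same invariants $I_\rho$.

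Let $k_0$ be a number field over which $Y$, the bundles and their connections are defined. The coordinates of $y_\infty$ and the matrices of the flags generate a finitely generated differential field over $k_0$. By Seidenberg's embedding theorem (\cite{Seidenberg}; see also \cite{PPR}), such a field embeds, as a differential field over $k_0\subset\CC$, into the field of meromorphic functions on a disc $\Delta$.

After shrinking $\Delta$, we obtain a map $y:\Delta\to Y(\CC)$ satisfying the hypotheses of Lemma \ref{LAS}. In the flat trivialization over $\Delta$, the horizontal flags become constant flags $N_\rho$ in $U_\rho$. The lift $\tilde y(\Delta)$ lies in the closed subvariety
\[T'=\{w\in\check\Omega:\ \inv(\omega_\rho(w),N_\rho)\geq I_\rho\text{ for all }\rho\in\co\}.\]

\emph{Step 4: the codimension of $T'$.}
The variety $\check\Omega$ is a product of flag varieties, one for each non-compact factor of $H'_\RR$. If $\rho$ belongs to a compact factor, then $\omega_\rho$ is $0$ or $U_\rho$, and $I_\rho=0$. Otherwise, by Proposition \ref{Plarge}, $\omega_\rho$ identifies the corresponding factor of $\check\Omega$ with one of the varieties in Lemma \ref{LSchubert}.

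For each non-compact factor to which some $\rho\in\co$ belongs, apply Lemma \ref{LSchubert} to such a $\rho$ with $I_\rho$ maximal. There are at most $f$ of these factors, and at most four embeddings belong to each. By \eqref{Einv} and $f\leq2h/g\leq h/8$,
\[\operatorname{codim}T'\ \geq\ \frac13\left(\frac14\sum_{\rho\in\co}I_\rho-f\right)\ \geq\ \frac13\left(3n+\frac h8-f\right)\ \geq\ n.\]
Since $\dim Y\leq n$, this contradicts Lemma \ref{LAS}.
\end{proof}

\section{Applications}\label{Sapp}

\subsection{Newton polygons with badly approximable slopes}\mbox{}

\begin{lemma}\label{Lbad}
Suppose $g\geq10^5$. There is a symmetric Newton polygon $\xi$ of height $2g$, without the slope $1/2$, such that
\[\kappa_f(\xi)\geq\frac{g^2}{288\log g}\qquad\text{for all }1\leq f\leq\frac g{18\log g}.\]
\end{lemma}

\begin{proof}
Let $s=\lceil8\log g\rceil\leq9\log g$. Choose a prime $d$ with $g/2s<d\leq g/s$. It is odd. Choose $a_1,\ldots,a_s$ independently and uniformly in $\{1,\ldots,(d-1)/2\}$.

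For $1\leq f<d$, the variables $\|2fa_i/d\|$ are independent, lie in $[0,1/2]$, and have mean $(d+1)/4d>1/4$. By Hoeffding's inequality \cite{Hoeffding}, their sum is at most $s/8$ with probability at most $e^{-s/8}\leq1/g$. There are fewer than $g$ values of $f$. So for some choice of the $a_i$, the sum exceeds $s/8$ for all $1\leq f<d$. Set
\[\xi=ord^{\,g-sd}\oplus\bigoplus_{i=1}^s(a_i/d,\,1-a_i/d).\]
For $1\leq f<d$, we have $\kappa_f(\xi)\geq d^2s/8\geq g^2/32s$. This gives the result, since $s\leq9\log g$ and $d>g/(18\log g)$.
\end{proof}

\subsection{Curves on abelian varieties}\mbox{}

\begin{theorem}[Theorem \ref{Tintro1}]\label{Tgenus}
Let $g\geq16$. There are infinitely many isogeny classes of simple abelian varieties of dimension $g$ over $\bfp$ containing no curve of geometric genus at most $h$, in the following cases:
\begin{enumerate}
\item $h=\lfloor10^{-5}g^2/\log g\rfloor$, and $p$ is sufficiently large;
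\item $h=\lfloor g^2/700\rfloor$, and $p$ is sufficiently large and splits completely in a certain number field depending on $g$.
\end{enumerate}
\end{theorem}

\begin{proof}
A simple abelian variety is an isogeny factor of the Jacobian of the normalization of any curve on it. If $h<g$, the result thus follows from Proposition \ref{Pexist}. So assume $h\geq g$. This forces $g\geq10^5$ in case (1) and $g\geq700$ in case (2).

Let $S$ be the disjoint union of the moduli spaces of smooth curves of genus $2,\ldots,h$ with level $3$ structure. Let $\CA$ be the universal Jacobian, and take $n=3h$. Then $108n+9h=333h$ and $h<g(g-1)$.

In case (1), take $\xi$ as in Lemma \ref{Lbad}. We have $2h/g\leq g/(18\log g)$ and $333h\leq g^2/(288\log g)$. So Theorem \ref{Tmain}(1) applies.

In case (2), take $\xi=(1/4,3/4)^{\lfloor g/4\rfloor}\oplus ord^{\,g-4\lfloor g/4\rfloor}$. Then $\kappa_1(\xi)\geq(g-3)^2/2\geq333h$. So Theorem \ref{Tmain}(2) applies.

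In both cases, the set $\mathcal K_p$ is finite for the primes in the statement. By Proposition \ref{Pexist}, there are infinitely many isogeny classes of abelian varieties $B$ of Weyl type with Newton polygon $\xi$ and $K_B^+\notin\mathcal K_p$. None of them is an isogeny factor of the Jacobian of a curve of genus at most $h$.
\end{proof}

\begin{remark}\mbox{}
\begin{enumerate}
\item Let $\pi$ be the Weil number of one of these abelian varieties. Then no power of $\pi$ is a Frobenius eigenvalue of a smooth projective curve of genus at most $h$, over any finite field of characteristic $p$.
\item The proof uses nothing about the Torelli locus except its dimension. So Theorem \ref{Tgenus} holds with Jacobians replaced by the fibers of any abelian scheme over a $\Qb$-variety of dimension at most $3h$, of relative dimension at most $h$. The conditions on $p$ then depend on the family.
\end{enumerate}
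\end{remark}

\end{document}
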